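\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\VCG}{\mathrm{VCG}}

\begin{document}

\title{Short Bids Suffice for Robust Efficiency\\ in Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how expressive a sealed-bid auction has to be in order to perform well whatever the agents know about one another. Suppose that valuations are independent and that each agent wants at most $d$ items. We show that a \emph{constant} number of package bids per agent preserves a $1-\epsilon$ fraction of the optimal welfare, even with arbitrary complementarities. The constant depends only on $d$ and $\epsilon$, and not on the number of items, the number of agents, or the distributions. For gross substitutes we then give a single prior-free auction with a constant number of bids in which \emph{every} equilibrium, under \emph{every} information structure, obtains a $1-\epsilon$ fraction of the optimal welfare. Up to an $\epsilon$ fraction of that welfare, every equilibrium also raises the truthful VCG revenue of the market in which each agent is absent with probability $\epsilon$. For unit demand, which includes position auctions with multi-dimensional types, $\mathrm{poly}(1/\epsilon)$ bids are enough. No large-market assumption or equilibrium refinement is used.
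\end{abstract}

\section{Introduction}

The designer of an auction rarely knows how values are distributed, or how much each participant has learned about the others. Nor can the designer usually ask for complete preferences, since there are too many items and bundles. European electricity auctions, for example, cap the number of package bids~\cite{HuHu}. One would therefore like an auction that has short bids and is also robust to the information of the agents.

D\"utting, Fischer, and Parkes~\cite{DFP} found these two aims to be in conflict. They studied position auctions with one-dimensional types, under complete information and under independent and identically distributed private values. In both cases they required that an efficient equilibrium exist and that every such equilibrium raise the truthful revenue of the Vickrey-Clarke-Groves (VCG) mechanism. Among the standard formats only a first-price auction with a separate bid for every position passes this test, so bids have to be richer than types. They left open whether robustness calls for such expressiveness elsewhere, and singled out combinatorial auctions.

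Later results give little reason to hope for short bids. Simultaneous first-price auctions take a bid for every item and still lose a constant fraction of the welfare~\cite{CKST}. For worst-case valuations, sealed bids of polylogarithmic length lose a polynomial factor, even if agents have unit demand and follow instructions~\cite{DNO}. This leads to the question we study:
\begin{quote}
If valuations are independent, can one sealed-bid auction, with a number of bids that does not grow with the market, be almost efficient and raise competitive revenue in all equilibria and under all information structures?
\end{quote}

\paragraph{Our contribution}

We consider agents who want at most $d$ items and whose valuations come from arbitrary independent distributions. Our first result sets incentives aside. Each agent can select $(d/\epsilon)^{O(d/\epsilon)}$ bundles, without seeing the valuations of the others, such that the best allocation of selected bundles has a $1-\epsilon$ fraction of the optimal expected welfare (Theorem~\ref{thm:lists}). Complementarities are unrestricted, and values may be unbounded. For unit demand the number of selected items is $\mathrm{poly}(1/\epsilon)$. It follows that the VCG mechanism with a constant cap on package bids has an almost efficient Bayes-Nash equilibrium. In any bidding language $(1/\epsilon)^{\Omega(d)}$ bits are needed for small $\epsilon$ (Proposition~\ref{pro:lower}), so neither the bound on demand nor the loss of $\epsilon$ can be dispensed with.

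Our second result answers the question for gross substitutes (Theorem~\ref{thm:robust}). In the \emph{shortlist auction} each agent bids on a constant number of items of its own choice. The seller withholds a few items at random, occasionally ignores a few agents, and runs the VCG mechanism. With very small probability it posts a random price instead. Every equilibrium of this auction obtains a $1-\epsilon$ fraction of the optimal welfare. This holds under complete information, when agents know only their own valuations, and when they receive arbitrary correlated signals about one another. Up to an $\epsilon$ fraction of the optimal welfare, revenue is at least the truthful revenue of the unrestricted VCG mechanism when each agent is absent with probability $\epsilon$.

Thus, once an arbitrarily small loss is accepted, robustness is compatible with bids far \emph{less} expressive than the type space. This does not contradict~\cite{DFP}, whose requirements are exact and whose claim concerns the standard formats. Our revenue benchmark is also weaker than theirs, and Section~\ref{sec:eq} shows that the shortlist auction cannot meet the stronger one. For valuations with complements we prove that a good equilibrium exists, and not that all equilibria are good. Our constants are large and have not been optimized.

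The proof of the first result starts from the fact that any part of an optimal allocation is optimal for the items it uses. As a consequence, the bundles won by a small random sample of the agents have low entropy given the valuations of that sample. Revealing them makes the bundles of the other agents predictable, and yet says so little about the market that a sample from a \emph{simulated} market serves almost as well. For the second result the obstacle is coordination: an improvement may require many agents to change their lists at once. We show that under random supply the gain from extending all lists together is bounded in terms of the gains from extending them one at a time.

\paragraph{Related work}

Closest to Theorem~\ref{thm:lists} is the work of Ahmadian, Cohen, and Roghani on local sparsification for bipartite matching. They first showed that short menus nearly preserve the maximum matching when a fractional solution is well spread~\cite{ACRa}, and then obtained near-optimality under general independent arrivals~\cite{ACRb}. This corresponds to unit demand with values in $\{0,1\}$, and we claim no novelty for that case of Theorem~\ref{thm:lists}. The theorem adds bundles with complementarities, for which neither augmenting paths nor item prices are available, and values of unbounded range. In the related stochastic matching problem, a sparse subgraph is fixed before edges are realized independently~\cite{BDH,BD,Beh}. Dobzinski, Nisan, and Oren~\cite{DNO} proved their lower bounds for sealed bids using correlated valuations, so independence cannot be dropped from our results.

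Equilibrium guarantees for item bidding and for mechanisms that maximize declared welfare are constant factors bounded away from one~\cite{CKS,FFGL,ST,BLNP}. The VCG mechanism with restricted bidding languages was studied in~\cite{HKMT,DHS}. Efficiency approaching one was obtained by Swinkels~\cite{Swi}, Feldman et al.~\cite{FILRS}, and Cole and Tao~\cite{CT} for large markets with many copies of each good. We take from this literature the idea of using noise in supply and participation, but in our setting all items may be distinct.

Several of our tools are borrowed. Separating two disjoint sets by a random set goes back to H{\aa}stad and Wigderson~\cite{HW}, and conditioning on a random sample of coordinates to Montanari~\cite{Mon} and Raghavendra and Tan~\cite{RT}. Bounding the bias of an adaptive choice by its information content is standard~\cite{RZ}. Our reduction to a bounded range of values follows Gupta and Peng~\cite{GP} and, for unit demand, the composition lemma of Bernstein et al.~\cite{BCDLST}. The random price is the device of Becker, DeGroot, and Marschak~\cite{BDM}, and the double counting in Section~\ref{sec:supply} resembles the sampling lemma of G\"artner and Welzl~\cite{GW}.

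To our knowledge, it was not previously known that a bounded number of package bids can give near-optimal welfare, or that an auction with boundedly many bids can do so in every equilibrium, even for unit demand.

\section{Preliminaries}

There is a set $M$ of $m$ \emph{items} and a disjoint set $N$ of $n$ \emph{agents} with quasi-linear utilities. A \emph{valuation} is a monotone function $v_i:2^M\to\mathbb{R}_+$ with $v_i(\emptyset)=0$. All valuations have \emph{demand at most $d$}, meaning that $v_i(S)=\max\{v_i(S'):S'\subseteq S,\ |S'|\le d\}$. The case $d=1$ is unit demand. It includes position auctions in which each agent has an arbitrary value for each position. We write $X+j$ and $X-j$ for adding and removing an element, and $p(S)$ for $\sum_{j\in S}p_j$. Throughout, $0<\epsilon\le 1/2$.

The valuations $v_1,\dots,v_n$ are \emph{independent} random variables with $\E v_i(M)<\infty$, and their distribution is the \emph{prior}. For a profile $b$ of valuations, let $W(b;Q,R)$ be the maximum of $\sum_{i\in Q}b_i(S_i)$ over disjoint bundles $S_i\subseteq R$. Let $\OPT=\E W(v;N,M)$. The \emph{VCG mechanism} for agents $Q$ and items $R$ selects a maximizing allocation and charges each agent the loss it causes to the others according to their bids. A truthful agent $i\in Q$ then has utility $W(b;Q,R)-W(b;Q-i,R)$. We denote by $\VCG_\epsilon$ the expected revenue of this mechanism when all items are offered, bids are truthful and unrestricted, and each agent is absent independently with probability $\epsilon$.

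An \emph{information structure} consists of signals $s_1,\dots,s_n$ in standard Borel spaces, jointly distributed with $v$ in any way such that $v_i$ is a function of $s_i$. A strategy maps an agent's signal to a possibly random bid. In an \emph{equilibrium} no agent can increase its expected utility by changing its strategy. We call an information structure \emph{standard} if the signals are independent, or take finitely many values, or all equal $v$. This covers the usual models of incomplete information ($s_i=v_i$) and complete information ($s_i=v$). The restriction is used only for the existence of equilibria.

A set function $f$ satisfies \emph{gross substitutes} if for all $X,Y$ and $x\in X\setminus Y$,
\begin{equation}\label{eq:gs}
f(X)+f(Y)\le\max\Bigl\{f(X-x)+f(Y+x),\ \max_{y\in Y\setminus X}\bigl(f(X-x+y)+f(Y+x-y)\bigr)\Bigr\}.
\end{equation}
This is equivalent to the definition in terms of demand~\cite{FY}, and it holds for unit demand. We use the following known results.
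\begin{enumerate}
\item[(F1)] If $f$ and $f'$ satisfy gross substitutes, then so do $S\mapsto f(S\cap A)$, the sum of $f$ and any additive function, and the convolution $S\mapsto\max_{X\subseteq S}(f(X)+f'(S\setminus X))$~\cite{Mur}.
\item[(F2)] For gross substitutes valuations $b$, the prices $p_j=W(b;Q,R)-W(b;Q,R-j)$, $j\in R$, are Walrasian~\cite{GS}. That is, $W(b;Q,R)=p(R)+\sum_{i\in Q}\max_{S\subseteq R}(b_i(S)-p(S))$.
\item[(F3)] For gross substitutes valuations $b$, the function $Q\mapsto W(b;Q,R)$ is submodular~\cite{AM}.
\item[(F4)] Let $F\ge0$ be a function of independent random variables. Suppose there are functions $F^{(i)}$ not depending on the $i$th variable with $0\le F-F^{(i)}\le1$ and $\sum_i(F-F^{(i)})\le F$. Then $\ln\E e^{\lambda F}\le(e^\lambda-1)\E F$ for all $\lambda>0$~\cite{BLM}.
\end{enumerate}

\section{Communication Analysis}\label{sec:lists}

We first determine how many bids are needed by agents who cooperate. An \emph{offer} of agent $i$ is a set $S+i\subseteq M\cup N$, where $S\subseteq M$ and $1\le|S|\le d$. Its \emph{weight} is $v_i(S)$, and it has at most $D=d+1$ elements. A \emph{packing} is a set $P$ of pairwise disjoint offers, and $w(P)$ is its total weight. The maximum weight of a packing is $W=W(v;N,M)$. A \emph{list rule} $L$ assigns to each agent $i$ a set $L_i(v_i)$ of its own offers. We write $W^L$ for the maximum weight of a packing of listed offers.

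\begin{theorem}\label{thm:lists}
There is a number $\ell(d,\epsilon)=(d/\epsilon)^{O(d/\epsilon)}$, with $\ell(1,\epsilon)=(1/\epsilon)^{O(1)}$, such that every prior admits a list rule $L$ with lists of size at most $\ell(d,\epsilon)$ and $\E W^L\ge(1-\epsilon)\OPT$.
\end{theorem}

The list rule depends on the prior, but the seller does not need to know it. In the VCG mechanism \emph{with $\ell$ package bids}, each agent names at most $\ell$ bundles of size at most $d$ together with a bid for each, and receives one of these bundles or nothing. The next two results are proved in Appendices~\ref{app:existence} and~\ref{app:lower}.

\begin{corollary}\label{cor:xor}
For every prior and every standard information structure, the VCG mechanism with $\ell(d,\epsilon)$ package bids has an equilibrium with expected welfare at least $(1-\epsilon)\OPT$.
\end{corollary}

\begin{proposition}\label{pro:lower}
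There is a constant $c>0$ such that for all $d$ and all $\epsilon\le c$, some prior has the following property. If agents see only their own valuations and simultaneously send messages of at most $(c/\epsilon)^{d/2}$ bits, then every allocation rule has expected welfare below $(1-\epsilon)\OPT$.
\end{proposition}

We prove Theorem~\ref{thm:lists} for weights in a bounded range first, and then combine the ranges. For an interval $I$, define $W_I$ and $W^L_I$ like $W$ and $W^L$, but using only offers with weight in $I$. A \emph{random} list rule is drawn independently of $v$. The following lemmas are proved in Section~\ref{sec:range} and Appendix~\ref{app:windows}.

\begin{lemma}\label{lem:range}
For $\Lambda>1$ and $0<\alpha\le1/4$ there is $\ell_1=(\Lambda d/\alpha)^{O(d)}$ with the following property. For every prior and every interval $I=[a,\Lambda a)$ there is a random list rule $L$, whose lists consist of at most $\ell_1$ offers with weight in $I$, such that
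\[
\E W^L\ge(1-\alpha)\E W_I\qquad\text{and}\qquad\E|\{i:L_i\ne\emptyset\}|\le\ell_1\E W_I/a .
\]
\end{lemma}

\begin{lemma}\label{lem:windows}
For $0<\alpha\le1/4$ there is $\Lambda=(d/\alpha)^{O(1/\alpha)}$, with $\Lambda=O(\alpha^{-3})$ if $d=1$, with the following property. For every prior there are intervals $I_c=[a_c,\Lambda a_c)$, $c\in\mathbb{Z}$, with $a_{c+1}\ge2a_c$, such that $\sum_cW_{I_c}\le8W$ and every list rule $L$ satisfies
\[
\E W^L\ge(1-10\alpha)\OPT-\sum_c\E\bigl[W_{I_c}-W^L_{I_c}\bigr].
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
Let $\alpha=\epsilon/26$. Take the intervals of Lemma~\ref{lem:windows}, and for each $I_c$ draw a list rule $L^c$ as in Lemma~\ref{lem:range}. The union $L$ of these rules has $\E W^L\ge(1-10\alpha-8\alpha)\OPT$.

The lists in $L$ may be long, so we prune them. For an agent $i$ with a non-empty list, let $c(i)$ be the largest $c$ with $L_i^c\neq\emptyset$, and discard the offers of $i$ with weight below $\alpha a_{c(i)}/\ell_1$. A packing contains at most one offer of each agent, so the expected loss is at most
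\[
\sum_c\frac{\alpha a_c}{\ell_1}\,\E|\{i:L^c_i\ne\emptyset\}|\le\alpha\sum_c\E W_{I_c}\le8\alpha\OPT .
\]
If an offer in $L_i^c$ survives, then $\Lambda a_c>\alpha a_{c(i)}/\ell_1$, and hence $0\le c(i)-c<\log_2(\Lambda\ell_1/\alpha)$. Each list now has at most $\ell_1(1+\log_2(\Lambda\ell_1/\alpha))$ offers, which is of the claimed order. Finally, some realization of the random rule does at least as well as its average.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:range}}\label{sec:range}

Scale so that $a=1$, and disregard all offers whose weight is not in $I$. Give the possible offers fixed secondary weights $2^{-1},2^{-2},\dots$, and compare packings of equal weight by their total secondary weight. Every family of offers then has a unique \emph{best} packing. Let $P^*$ be the best packing overall, and let $\mu=\E|P^*|\le\E W_I$. Set
\[
x=\Lambda D/\alpha,\qquad\rho=\lceil\log_2(4\Lambda/\alpha)\rceil,\qquad\tau=(30x)^{-3},\qquad\kappa=(30x)^{8D}.
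\]
Since $2^\rho\le4x$ and $4e^2\le30$, these parameters satisfy
\begin{equation}\label{eq:par}
D\ln\frac{e^22^\rho}{\tau}\le\frac{\ln\kappa}{2}\qquad\text{and}\qquad
\max\Bigl\{\Lambda2^{-\rho},\ \rho\tau,\ \frac{2\Lambda\tau\ln\kappa}{\alpha}\Bigr\}\le\frac\alpha4 .
\end{equation}
We write $H$ for Shannon entropy with natural logarithms.

\paragraph{Lists with advice}
We begin with lists that also depend on public advice about the realized market. The advice $\Pi_r$ and the lists $L_i^r=L_i^r(v_i,\Pi_r)$ are built in rounds $r=1,\dots,\rho$, starting from no advice and empty lists. In round $r$, let $Y_i^r$ be the offer of agent $i$ in $P^*$ if there is one and it is not in $L_i^{r-1}$, and let $Y_i^r=\bot$ otherwise. Let $T_r$ contain each agent with probability $\tau$, independently of everything else. Define
\[
\Pi_r=(\Pi_{r-1},T_r,v_{T_r},Y^r_{T_r})\qquad\text{and}\qquad
L_i^r=L_i^{r-1}\cup\{\text{offers }o:\Pr[Y_i^r=o\mid v_i,\Pi_r]\ge1/\kappa\}.
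\]
We fix versions of the conditional distributions that are defined for all arguments, so that each round adds at most $\kappa$ offers to a list. Let $\mu_r$ be the expected number of offers in $P^*$ that are unlisted after round $r$. We claim that
\begin{equation}\label{eq:round}
h_r:=H(Y^r_{T_r}\mid\Pi_{r-1},T_r,v_{T_r})\le2^{-r}\tau\mu\ln\kappa\qquad\text{and}\qquad\mu_r\le2^{-r}\mu .
\end{equation}

As $\mu_0=\mu$, we may assume inductively that $\mu_{r-1}\le2^{1-r}\mu$. Let $P'\subseteq P^*$ consist of the offers in $Y^r_{T_r}$, and let $q=2^{1-r}\tau$. Then $\E|P'|=\tau\mu_{r-1}\le q\mu$. An observer who knows $(\Pi_{r-1},T_r,v_{T_r})$ can try to guess $P'$ as follows. Draw a set $X\subseteq M\cup N$ that contains each element independently with probability $q$, and output the best packing $\hat P$ of offers that belong to agents in $T_r$, are not in $L^{r-1}$, and are contained in $X$.

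Suppose that $X$ contains every offer in $P'$ and is disjoint from every offer in $P^*\setminus P'$. Then $P'$ is a candidate for $\hat P$, and $(P^*\setminus P')\cup\hat P$ is a packing. Because $P^*$ is the best packing, $\hat P=P'$. The guess is therefore correct with probability at least $q^{D|P'|}(1-q)^{D|P^*|}$. Entropy is at most cross-entropy, and $-\ln(1-q)\le2q$, so
\[
h_r\le D\,\E|P'|\ln(1/q)+2qD\mu\le q\mu D\ln(e^2/q).
\]
By~\eqref{eq:par} this gives the first part of~\eqref{eq:round}.

For the second part, let $h_{r,i}(T')=H(Y_i^r\mid\Pi_{r-1},v_i,v_{T'},Y^r_{T'})$ for a fixed set $T'\not\ni i$. Since conditioning reduces entropy, the chain rule gives $H(Y^r_{T'}\mid\Pi_{r-1},v_{T'})\ge\sum_{i\in T'}h_{r,i}(T'-i)$ for every fixed $T'$. Averaging over $T_r$,
\[
h_r\ge\tau\sum_i\E h_{r,i}(T_r-i)\ge\tau\sum_iH(Y_i^r\mid v_i,\Pi_r),
\]
where the last step uses $H(Y_i^r\mid v_i,\Pi_r)=(1-\tau)\E h_{r,i}(T_r-i)$. If the offer of agent $i$ in $P^*$ is unlisted after round $r$, then $Y_i^r$ has taken a value of conditional probability below $1/\kappa$. By Markov's inequality this happens with probability at most $H(Y_i^r\mid v_i,\Pi_r)/\ln\kappa$. Hence $\mu_r\le h_r/(\tau\ln\kappa)\le2^{-r}\mu$, which proves~\eqref{eq:round}.

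\paragraph{Removing the advice}
Let $T=\bigcup_rT_r$. The final advice can be written as $\Pi=(Z,Y)$, with $Z=(T_1,\dots,T_\rho,v_T)$ and $Y=(Y^1_{T_1},\dots,Y^\rho_{T_\rho})$. By the chain rule and~\eqref{eq:round},
\begin{equation}\label{eq:total}
H(Y\mid Z)\le\sum_rh_r\le\tau\mu\ln\kappa\le\mu .
\end{equation}
Each fixed value $\pi$ of the advice defines a list rule $L^\pi$: agents in $T$ list nothing, and each other agent lists the offers in $L_i^\rho(v_i,\pi)$ that have weight in $I$. Let $F_\pi(v)=W^{L^\pi}$, and let $G_\pi(v)$ be the number of non-empty lists. Write $\bar F_\pi$ and $\bar G_\pi$ for their expectations under the prior. Our random list rule is $L^{\Pi'}$, where $\Pi'$ is a copy of $\Pi$ independent of $v$. The two quantities in the lemma are thus $\E\bar F_\Pi$ and $\E\bar G_\Pi$.

With the true advice, an offer in $P^*$ is lost only if it is unlisted or its agent is in $T$. Moreover, round $r$ adds at most $\kappa\Pr[Y_i^r\ne\bot\mid v_i,\Pi_r]$ offers to the list of agent $i$. Therefore
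\begin{equation}\label{eq:advice}
\E F_\Pi(v)\ge(1-\rho\tau)\E W_I-\Lambda\mu_\rho\ge(1-\alpha/2)\E W_I,\qquad
\E G_\Pi(v)\le\kappa\sum_r\mu_{r-1}\le2\kappa\mu .
\end{equation}

To pass to independent advice, consider functions $\varphi_\pi(v)$ that depend only on $v_{N\setminus T}$ and satisfy $\E e^{\varphi_\pi(v)}\le1$ under the prior for each fixed $\pi$. Since valuations are independent, $v_{N\setminus T}$ still follows the prior given $Z$. If $p(y\mid Z)$ is the conditional distribution of $Y$, then
\[
\E\bigl[p(Y\mid Z)\,e^{\varphi_\Pi(v)}\bigm|Z\bigr]\le\sum_yp(y\mid Z)\,\E\bigl[e^{\varphi_{(Z,y)}(v)}\bigm|Z\bigr]\le1,
\]
and Jensen's inequality yields
\begin{equation}\label{eq:transfer}
\E\varphi_\Pi(v)\le H(Y\mid Z).
\end{equation}

Removing agent $i$ lowers $F_\pi$ by at most the weight of its offer in a fixed maximum packing. These weights are at most $\Lambda$ and sum to $F_\pi$, so (F4) applies to $F_\pi/\Lambda$. We may thus take $\varphi_\pi=(\lambda F_\pi-(e^\lambda-1)\bar F_\pi)/\Lambda$ with $\lambda=\alpha/2$. Using \eqref{eq:par}, \eqref{eq:total}, \eqref{eq:advice}, and $\lambda/(e^\lambda-1)\ge1-\lambda/2$,
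\[
\E\bar F_\Pi\ge\frac{\lambda}{e^\lambda-1}\Bigl(\E F_\Pi(v)-\frac{\Lambda\tau\mu\ln\kappa}{\lambda}\Bigr)
\ge\Bigl(1-\frac\alpha4\Bigr)\Bigl(1-\frac{3\alpha}4\Bigr)\E W_I\ge(1-\alpha)\E W_I .
\]
Finally, $G_\pi$ is a sum of independent indicators, so we may take $\varphi_\pi=(1-1/e)\bar G_\pi-G_\pi$ in~\eqref{eq:transfer}. This gives $\E\bar G_\Pi\le(2\kappa+1)\mu/(1-1/e)\le5\kappa\mu$. The lemma follows with $\ell_1=5\rho\kappa$.\qed

\section{Equilibrium Analysis}\label{sec:eq}

We now turn to an auction all of whose equilibria are good. Its parameters depend only on $d$ and $\epsilon$:
\[
\eta=\frac\epsilon3,\qquad\delta=\frac{\eta^2}{12d^2},\qquad\gamma=\frac{\eta\delta^2}{8},\qquad
K_0=2d\,\ell(d,\eta^2/2),\qquad K=\Bigl\lceil\frac{dK_0}{\gamma}\Bigr\rceil .
\]
Thus $K=(d/\epsilon)^{O(d/\epsilon^2)}$, and $K=\mathrm{poly}(1/\epsilon)$ for unit demand. For $a\in[0,1]$, let $Q_a$ contain each agent independently with probability $a$.

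In the \emph{shortlist auction}, agent $i$ submits a set $A_i$ of at most $K$ items and a gross substitutes valuation $b_i$ with demand at most $d$ and $b_i(S)=b_i(S\cap A_i)$. Such a bid is specified by at most $K^d$ values. It is \emph{truthful on $A_i$} if $b_i(S)=v_i(S\cap A_i)$. After receiving the bids, the seller does the following.
\begin{enumerate}
\item With probability $\gamma$, it picks an agent $i$ and a set $S\subseteq A_i$ uniformly at random, and a price from the standard exponential distribution. It sells $S$ to $i$ at this price if the price is at most $b_i(S)$, and sells nothing else.
\item Otherwise it draws a set $R$ that contains each item independently with probability $1-\delta$. It sets $Q=N$ with probability $1-\eta$ and $Q=Q_{1-\eta}$ with probability $\eta$. It then runs the VCG mechanism for $Q$ and $R$, giving each agent only items from its shortlist.
\end{enumerate}

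\begin{theorem}\label{thm:robust}
Assume that valuations are independent, satisfy gross substitutes, and have demand at most $d$. Under every information structure, every equilibrium of the shortlist auction has
\begin{enumerate}
\item expected welfare at least $(1-\epsilon)\OPT$, and
\item expected revenue at least $\VCG_\epsilon-\epsilon\,\OPT$.
\end{enumerate}
Under every standard information structure an equilibrium exists.
\end{theorem}

The benchmark $\VCG_\epsilon$ cannot be replaced by $\VCG_0$. Suppose that each of $m$ agents has value $2$ for an item of its own, and one further agent has value $1$ for any single item. Then $\OPT=2m$ and $\VCG_0=m$. All of this revenue is due to the last agent, who can bid on only $K$ items.

To prove the theorem we compare the equilibrium shortlists with those from Theorem~\ref{thm:lists}. Given truthful bids $b$ on sets $A_i$, and further sets $A_i^*$, let $\tilde b_i$ be the truthful bid on $A_i\cup A_i^*$. The gain from extending the shortlist of agent $i$ alone is
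\[
g_i(Q,R)=W(\tilde b_i,b_{-i};Q,R)-W(b;Q,R)\ge0 .
\]
The first lemma below says that these gains are small in equilibrium, and the second that they control the gain from a joint change. They are proved in Sections~\ref{sec:gain} and~\ref{sec:supply}.

\begin{lemma}\label{lem:gain}
In every equilibrium, bids are almost surely truthful on the shortlists. If each $A_i^*$ is a function of $v_i$ with $|A_i^*|\le K_0$, then $\sum_i\E g_i(Q_a,R)\le(4\gamma/\eta)\OPT$ for $a\in\{1-\eta,1\}$.
\end{lemma}

\begin{lemma}\label{lem:supply}
Fix the valuations, the set $Q$, the sets $A_i$ and $A_i^*$, and truthful bids $b$ on the sets $A_i$. Let $O_i\subseteq A_i^*$, $i\in Q$, be disjoint bundles of size at most $d$. Then
\[
\E_RW(b;Q,R)\ge(1-5d^2\delta)\sum_{i\in Q}v_i(O_i)-\frac2\delta\sum_{i\in Q}\E_R\,g_i(Q,R).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Existence is shown in Appendix~\ref{app:existence}. Fix an equilibrium with random bids $b$, and let
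\[
U(a)=\E W(b;Q_a,R)\qquad\text{and}\qquad V(a)=\E W(v;Q_a,M).
\]
By Lemma~\ref{lem:gain} the bids are truthful, so $U(a)\le V(a)\le\OPT$.

For each $a\in\{1-\eta,1\}$, apply Theorem~\ref{thm:lists} with accuracy $\eta^2/2$ to the prior in which the valuations outside $Q_a$ are replaced by zero. These valuations are still independent. Let $A_i^*$ contain all items that agent $i$ lists at valuation $v_i$ under either of the two rules, so that $|A_i^*|\le K_0$. For both values of $a$ we obtain disjoint bundles $O_i\subseteq A_i^*$, determined by $v$ and $Q_a$, with $\E\sum_{i\in Q_a}v_i(O_i)\ge(1-\eta^2/2)V(a)$. Since $R$ is independent of $(v,b,Q_a)$, the two lemmas give
\begin{equation}\label{eq:UV}
U(a)\ge V(a)-\Bigl(\frac{\eta^2}2+5d^2\delta+\frac{8\gamma}{\eta\delta}\Bigr)\OPT\ge V(a)-\eta^2\OPT .
\end{equation}
Expected welfare is therefore at least $(1-\gamma)(1-\eta)U(1)\ge(1-3\eta)\OPT$.

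For revenue, note that $U$ and $V$ are polynomials in $a$. Their second derivatives are sums of expected second differences in $Q$, so both are concave by (F3). The total utility of the agents in the unrestricted VCG mechanism for $Q_a$ is $aV'(a)$, and hence
\[
\VCG_{1-a}=V(a)-aV'(a).
\]
By concavity this is non-decreasing in $a$. In the same way, the expected revenue of the shortlist auction in its second case with $Q=N$ is $U(1)-U'(1)$. By concavity of $U$, then~\eqref{eq:UV} and $U(1)\le V(1)$, and finally $V(1)\le V(1-\eta)+\eta V'(1-\eta)$,
\begin{align*}
U(1)-U'(1)&\ge\frac{U(1-\eta)-(1-\eta)U(1)}{\eta}\\
&\ge\frac{V(1-\eta)-(1-\eta)V(1)}{\eta}-\eta\OPT\ \ge\ \VCG_\eta-\eta\OPT .
\end{align*}
This case has probability at least $1-2\eta$, its expected revenue is at most $\OPT$, and payments are never negative. Expected revenue is thus at least $\VCG_\eta-3\eta\OPT\ge\VCG_\epsilon-\epsilon\OPT$.
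\end{proof}

\subsection{Proof of Lemma~\ref{lem:gain}}\label{sec:gain}

Fix a shortlist $A_i$. The truthful bid on $A_i$ is permitted by (F1). It maximizes the utility of agent $i$ in the VCG mechanism for all $Q$, $R$, and bids of the others. It is also the unique maximizer of expected utility under the random price, because every subset of $A_i$ may be picked and the price has positive density on $(0,\infty)$. Equilibrium bids are hence truthful almost surely.

Let $Q$ be distributed as in the auction, and write $g_i=g_i(Q,R)$ and $f_i=W(b;Q,R)-W(b;Q-i,R)$. Then $\sum_i\E f_i\le\OPT$. Since $\E v_i(M)\le\OPT$, the equilibrium utility of agent $i$ is at most $(1-\gamma)\E f_i+\gamma\OPT/n$.

Consider the following deviation. The agent draws $A_i$ as in equilibrium and forms $A_i\cup A_i^*$, which it can do because it knows $v_i$. If this set has more than $K$ items, the agent keeps $K$ of them uniformly at random. It then bids truthfully. With the bid $\tilde b_i$ its VCG utility would be $f_i+g_i$, and some optimal allocation would give it at most $d$ items, all from $A_i\cup A_i^*$. Each item is dropped with probability at most $K_0/K$, so these items are all kept with probability at least $1-\gamma$. If they are, its VCG utility is still $f_i+g_i$, and otherwise it is non-negative. As the deviation is not profitable,
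\[
(1-\gamma)^2\,\E[f_i+g_i]\le(1-\gamma)\E f_i+\gamma\OPT/n .
\]
Summing over $i$ gives $(1-\gamma)\sum_i\E g_i\le\gamma\OPT+\gamma\OPT/(1-\gamma)$, and so $\sum_i\E g_i\le4\gamma\OPT$. The gains are non-negative and each of the two values of $a$ is used with probability at least $\eta$, which proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:supply}}\label{sec:supply}

We omit $Q$ from the notation, and first fix a consistent choice of optimal allocations. Subtract $\sum_{j\in S}\xi_{ij}$ from each $b_i(S)$, where the numbers $\xi_{ij}>0$ have distinct subset sums. If they are small enough, then for every $R\subseteq M$ the perturbed bids have a unique optimal allocation $(S_i(R))_{i\in Q}$, and it is optimal for $b$. Items may remain unallocated, so $|S_i(R)|\le d$. The perturbed bids satisfy gross substitutes by (F1).

Let $p_j=W(b;R)-W(b;R-j)$ and $u_i=\max_{S\subseteq R}(b_i(S)-p(S))$, both of which depend on $R$. We need two auxiliary lemmas. The first says that if an agent prefers an unlisted bundle at these prices, then extending its shortlist is useful either now or after one of its own items is withheld.

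\begin{lemma}\label{lem:price}
For all $i\in Q$ and $O\subseteq A_i^*\cap R$ with $|O|\le d$,
\[
v_i(O)-p(O)-u_i\le(d+1)g_i(R)+\sum_{j\in S_i(R)}g_i(R-j).
\]
\end{lemma}

\begin{proof}
Write $S_k=S_k(R)$. For the bids $(\tilde b_i,b_{-i})$, the prices in (F2) are $\tilde p_j=p_j+g_i(R)-g_i(R-j)\ge0$. Hence
\begin{align*}
W(b;R)+g_i(R)&\ge\tilde p(R)+v_i(O)-\tilde p(O)+\sum_{k\ne i}\bigl(b_k(S_k)-\tilde p(S_k)\bigr)\\
&\ge v_i(O)-\tilde p(O)+\tilde p(S_i)+W(b;R)-b_i(S_i).
\end{align*}
Now use $\tilde p(O)\le p(O)+d\,g_i(R)$, $\tilde p(S_i)\ge p(S_i)-\sum_{j\in S_i}g_i(R-j)$, and $b_i(S_i)-p(S_i)\le u_i$.
\end{proof}

The same set $R-j$ could arise from many sets $R$, in which case a small expected gain would be counted many times. The second auxiliary lemma will imply that this is rare.

\begin{lemma}\label{lem:pair}
Let $j,j'\notin R$ be distinct items with $j\in S_i(R+j)$ and $j'\in S_i(R+j')$. Then $S_i(R+j+j')$ contains $j$ or $j'$.
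\end{lemma}

\begin{proof}
Introduce copies $x,x'$ of $j,j'$ that only agent $i$ can use, and copies $y,y'$ that only the other agents can use. An agent is indifferent to copies it cannot use. For a set $X$ of copies, let $\Psi(X)$ be the optimal perturbed welfare from $R\cup X$. This is a convolution of the perturbed bids and the zero function, so it satisfies gross substitutes by (F1). The hypothesis and uniqueness of optimal allocations give $\Psi(x)>\Psi(y)$ and $\Psi(x')>\Psi(y')$.

Let $\theta(s,t)=\Psi(s)+\Psi(t)-\Psi(s,t)$. For distinct $s,t,u$, inequality~\eqref{eq:gs} with $X=\{s,t\}$ and $Y=\{u\}$ reads $\theta(s,t)\ge\min\{\theta(s,u),\theta(u,t)\}$. Applying it twice,
\[
\theta(y,y')\ge\min\{\theta(y,x'),\theta(x',x),\theta(x,y')\}.
\]
Let $(s,t)$ be a pair attaining this minimum. Each of the three pairs has $\Psi(s)+\Psi(t)>\Psi(y)+\Psi(y')$, so $\Psi(s,t)>\Psi(y,y')$. Each also consists of one copy of $j$ and one of $j'$, so $\Psi(s,t)$ is the value of an allocation of $R+j+j'$. But $\Psi(y,y')$ is the best value among the allocations that give neither item to $i$.
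\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:supply}]
Fix $i\in Q$, and let $\nu(R)$ be the number of items $j\notin R$ with $j\in S_i(R+j)$. Adding an item multiplies the probability of a set by $\omega=(1-\delta)/\delta$. Thus, for every function $h$,
\begin{equation}\label{eq:switch}
\E_R\sum_{j\in S_i(R)}h(R-j)=\omega\,\E_R[\nu(R)h(R)].
\end{equation}
By Lemma~\ref{lem:pair}, any two items counted by $\nu(R)$ can be labeled $j,j'$ such that $R'=R+j+j'$ satisfies $j\in S_i(R')$ and $j'\in S_i(R'-j)$. Each set $R'$ has at most $d^2$ such ordered pairs, and its probability is $\omega^2$ times that of $R$. Therefore $\E_R\binom{\nu(R)}2\le d^2/\omega^2$. Call $R$ \emph{exceptional} if $\nu(R-j)\ge2$ for some $j\in S_i(R)$. By~\eqref{eq:switch},
\[
\Pr[R\text{ is exceptional}]\le\omega\,\E_R\bigl[\nu(R)\mathbf 1_{\nu(R)\ge2}\bigr]\le2\omega\,\E_R\binom{\nu(R)}2\le4d^2\delta .
\]

Let $O_i^R=O_i$ if $O_i\subseteq R$ and $O_i^R=\emptyset$ otherwise, and put $z_i=v_i(O_i^R)-p(O_i^R)-u_i$. For exceptional $R$ we use $z_i\le v_i(O_i)$. For all other $R$ we use Lemma~\ref{lem:price}, followed by~\eqref{eq:switch} with $h=g_i\mathbf 1_{\nu\le1}$. This gives
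\[
\E_Rz_i\le4d^2\delta\,v_i(O_i)+(d+1+\omega)\,\E_Rg_i(R)\le4d^2\delta\,v_i(O_i)+\frac2\delta\,\E_Rg_i(R).
\]
The bundles $O_i^R$ are disjoint subsets of $R$, so by (F2),
\[
\sum_iv_i(O_i^R)\le p(R)+\sum_iu_i+\sum_iz_i=W(b;R)+\sum_iz_i .
\]
Taking expectations and using $\E_Rv_i(O_i^R)\ge(1-d\delta)v_i(O_i)$ completes the proof.
\end{proof}

\section{Conclusion and Future Work}

For independent valuations with bounded demand, the number of bids needed for near-optimal welfare is determined by the demand of a single agent and the desired accuracy. The size of the market plays no role. For gross substitutes, one auction with a bounded number of bids secures this welfare, together with competitive revenue, in every equilibrium and whatever the agents know about each other.

Three questions remain. The first is whether a natural auction with boundedly many bids can exclude bad equilibria in the presence of complements. The second is whether the bound in Theorem~\ref{thm:lists} can be improved to $(d/\epsilon)^{O(d)}$, which by Lemma~\ref{lem:range} suffices when the positive values lie within a factor $\mathrm{poly}(d/\epsilon)$ of each other. The third is whether agents can learn good shortlists efficiently from repeated play.

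\appendix

\section{Proof of Lemma~\ref{lem:windows}}\label{app:windows}

Let $B=\lceil2D/\alpha\rceil$, and disregard offers of weight zero. Call packings $P_c$, $c\in\mathbb{Z}$, \emph{separated} if for $c'<c$ every weight in $P_{c'}$ is at most $B^{c'-c}$ times every weight in $P_c$. Their union contains a packing of weight at least $(1-\alpha)\sum_cw(P_c)$. To see this, delete every offer that meets an offer from a packing of higher index. An offer of weight $z$ meets at most $D$ offers in each packing of lower index, and their total weight is at most $Dz\sum_{k\ge1}B^{-k}\le\alpha z$.

\paragraph{General demand}
Let $h=\lceil1/\alpha\rceil$, and for $r\in\{0,\dots,h-1\}$ consider the intervals $I_c=[B^{ch+r+1},B^{(c+1)h+r})$. Each positive weight is left uncovered for exactly one $r$, so we can choose $r$ with $\sum_c\E W_{I_c}\ge(1-\alpha)\OPT$. Packings from these intervals are separated. Hence $W\ge(1-\alpha)\sum_cW_{I_c}$ and $W^L\ge(1-\alpha)\sum_cW^L_{I_c}$, and both claims follow with $\Lambda=B^{h-1}$.

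\paragraph{Unit demand}
Here offers are edges of a bipartite graph and packings are matchings. We give a version of the argument in~\cite{BCDLST} with additive errors. Let $I_c=[B^{c-1},B^{c+2})$, so that $\Lambda=B^3$. Matchings from every fourth interval are separated, which gives $\sum_cW_{I_c}\le4W/(1-\alpha)\le8W$.

Fix $v$. Let $P_c$ be a matching attaining $W^L_{I_c}$, let $E=\bigcup_cP_c$, and let $P^*$ be a maximum-weight matching. Starting from $P=P^*$, we maintain a matching $P\subseteq P^*\cup E$ and process, one at a time, the finitely many $c$ for which $P^*$ has a weight in $[B^c,B^{c+1})$. In step $c$, an edge of $P$ is \emph{bad} if it is not in $E$ and has weight in $[B^c,B^{c+1})$. It is \emph{heavy} if its weight is at least $B^{c+2}$, and \emph{light} if its weight is below $B^{c-1}$. Let $P'$ denote the current set of edges of $P$ with weight in $I_c$. The symmetric difference of $P'$ and $P_c$ consists of paths and cycles, and contains all bad edges.

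First, for each end of a path that is covered by a heavy edge, delete from $P$ the bad edge on the path nearest to that end, if there is one. This costs at most $2B^{c+1}$ per heavy edge. In the new symmetric difference, no component with a bad edge has an end covered by a heavy edge.

Second, on every component that contains a bad edge, replace the edges of $P'$ by those of $P_c$, and delete any light edges at its ends. The result is a matching without bad edges. The opposite replacement would turn $P_c$ into a matching with weights in $I_c$, so the replacements cost at most $W_{I_c}-W^L_{I_c}$ in total. The light edges deleted for a component cost at most $2/B$ times the weight of a bad edge in it.

At the end $P\subseteq E$. Bad edges belong to $P^*$ and each is bad in at most one step, so the light edges cost at most $2W/B$ overall. An edge of weight $z$ in $P^*\cup E$ is heavy only in steps with $B^{c+2}\le z$, and is thus charged at most $4z/B$. These charges total at most $36W/B$. As $38/B\le10\alpha$, we obtain $W^L\ge(1-10\alpha)W-\sum_c(W_{I_c}-W^L_{I_c})$.\qed

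\section{Proof of Corollary~\ref{cor:xor} and of Existence in Theorem~\ref{thm:robust}}\label{app:existence}

In both mechanisms, reporting true values is optimal for any given list and any bids of the others. It therefore suffices to find an equilibrium of the game in which each agent chooses one of finitely many lists and bids truthfully on it. Let $A$ denote a profile of lists. For Corollary~\ref{cor:xor}, let $\Phi(A,v)$ be the maximum weight of a packing of listed offers. For the shortlist auction, let $\Phi(A,v)$ be $(1-\gamma)\E_{Q,R}W(b;Q,R)$ plus the sum of the agents' expected utilities from the random price. In both cases $\Phi$ is integrable, and the utility of agent $i$ differs from $\Phi$ by a term that does not depend on its list. Any strategy profile maximizing $\E\Phi$ is thus an equilibrium.

If signals take finitely many values, a maximizer can be chosen among the finitely many pure profiles. Under complete information we can maximize $\Phi$ for each $v$, breaking ties in a fixed order. If signals are independent, view a strategy as the vector of probabilities $\sigma_i(A_i\mid s_i)$. These vectors form a weak-$*$ compact subset of a finite power of $L^\infty$, and
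\[
\E\Phi=\sum_A\E\Bigl[\Phi(A,v)\prod_i\sigma_i(A_i\mid s_i)\Bigr].
\]
If $\Phi(A,\cdot)$ is replaced by a product of integrable functions of the individual signals, its term factors and is weak-$*$ continuous. Finite sums of such products are dense in $L^1$, and the resulting approximation is uniform in $\sigma$. Hence $\E\Phi$ is continuous and attains its maximum.

For Corollary~\ref{cor:xor}, $\E\Phi$ is the expected welfare. The list rule from Theorem~\ref{thm:lists} is a strategy profile under every information structure, so the maximum is at least $(1-\epsilon)\OPT$.\qed

\section{Proof of Proposition~\ref{pro:lower}}\label{app:lower}

Let $t=\lfloor1/(1604\epsilon)\rfloor\ge1$ and $m=200td$. Each item has a local agent who values only that item. Independently for each item, the value is $1$ with probability $1/t$, in which case we call the item \emph{cheap}, and $2$ otherwise. One further agent draws a family $\mathcal F$ that contains each set of $d$ items independently with probability $20^{-d}$. It has value $3d/2$ for every bundle that contains a member of $\mathcal F$, and value zero for all other bundles. Thus $\OPT\le401td$. Define the \emph{gain} of an allocation as its welfare minus the total value of the local agents.

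By the Chernoff bound there are at least $100d$ cheap items with probability at least $1-e^{-25}$. They form at least $100^d$ sets of size $d$, one of which is in $\mathcal F$ with probability at least $1-e^{-5}$. The optimal expected gain is therefore at least $0.99\cdot d/2$.

Now suppose that the further agent has at most $2^k$ messages, and let $X$ be the bundle it receives. The gain is at most $d/2$. It is positive only if $|X|<3d/2$ and $X$ contains a set $S\in\mathcal F$ with more than $d/2$ cheap items. For a fixed message $\sigma$ and a set $S$ of size $d$, let $a_S^\sigma$ be the probability that $|X|<3d/2$, $S\subseteq X$, and $S$ has more than $d/2$ cheap items. This probability is over the local agents and the allocation rule, which are independent of $\mathcal F$. We have
\[
a^\sigma_S\le\zeta:=2^dt^{-d/2}\qquad\text{and}\qquad\sum_Sa_S^\sigma\le2^{3d/2}\le3^d .
\]
Since $e^z\le1+(e-1)z$ on $[0,1]$, each message satisfies
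\[
\E\exp\Bigl(\sum_{S\in\mathcal F}a^\sigma_S/\zeta\Bigr)\le\exp\bigl((e-1)(3/20)^d/\zeta\bigr)\le\exp(0.26/\zeta).
\]
Summing over messages and applying Jensen's inequality, the probability of a positive gain is at most
\[
\E\max_\sigma\sum_{S\in\mathcal F}a_S^\sigma\le\zeta k\ln2+0.26 .
\]
If $k\le\frac15(t/4)^{d/2}$, this is at most $0.46$. The expected loss then exceeds $d/4\ge\OPT/(1604t)\ge\epsilon\OPT$. For a small enough absolute constant $c$ and all $\epsilon\le c$ we have $(c/\epsilon)^{d/2}\le\frac15(t/4)^{d/2}$, which proves the claim.\qed

\end{document}
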